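\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sett}[thm]{Setting}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
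\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Lie}{Lie}

\title{Higher syzygies of general polarized abelian varieties of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $p$ there is a constant $C_p$ such that a general polarized abelian variety $(X,L)$ of any dimension $g$ and any type satisfies property $(N_p)$ if $\chi(L)\geq C_p4^g$. For type $(1,\dots,1,d)$, the condition $d\geq(4p+4)^{2p+1}2^g$ suffices. Both bounds are optimal up to a factor depending only on $p$, whereas the bounds obtained from basepoint-freeness thresholds are at least $(p+2)^g$. The proof uses families of inseparable covers of superspecial abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

The results of this paper concern complex abelian varieties, although a part of the proof takes place in positive characteristic.

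Let $(X,L)$ be a polarized abelian variety of dimension $g$, and let $K_{i,j}(X,L)$ be the homology of the Koszul complex
\[
\wedge^{i+1}H^0(L)\otimes H^0(L^{j-1})\to\wedge^{i}H^0(L)\otimes H^0(L^{j})\to\wedge^{i-1}H^0(L)\otimes H^0(L^{j+1}).
\]
Property $(N_p)$ means that $K_{i,j}(X,L)=0$ for $i\leq p$ and $j\geq2$. Thus $(N_0)$ is projective normality, $(N_1)$ adds that the ideal of $X$ is generated by quadrics, and $(N_2)$ adds that the relations among these quadrics are generated by linear ones.

By a theorem of G.~Pareschi \cite{Pa}, $L^{p+3}$ always satisfies $(N_p)$. For $L$ itself, one looks for a lower bound on $\chi(L)$ which implies $(N_p)$ when $(X,L)$ is general of a given type. Extending the work \cite{HT} of J.-M.~Hwang and W.-K.~To, R.~Lazarsfeld, G.~Pareschi and M.~Popa \cite{LPP} obtained the bound $\chi(L)>(4g(p+2))^g/(2\cdot g!)$. Z.~Jiang \cite{Ji} improved it to $\chi(L)>(2g(p+2))^g/g!$. For type $(1,\dots,1,d)$, A.~Ito \cite{I1} showed that $d\geq\sum_{i=0}^g(p+2)^i$ is enough. In the case $p=0$, Ito \cite{I2} found the best bound valid for all types, namely $\chi(L)>2^{2g-1}$.

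Each of these conditions implies that the basepoint-freeness threshold $\beta(L)$ of \cite{JP} is less than $1/(p+2)$, which gives $(N_p)$ by \cite{JP,Ca}. Since $\beta(L)\geq\chi(L)^{-1/g}$, this approach says nothing when $\chi(L)\leq(p+2)^g$. Our main result shows that the correct base of the exponential does not depend on $p$.

\begin{thm}\label{thm_all}
For every integer $p\geq0$ there is a constant $C_p$ with the following property. A general polarized abelian variety $(X,L)$ of any dimension $g$ and any type satisfies $(N_p)$ if
\[
\chi(L)\geq C_p\,4^g.
\]
\end{thm}

Type $(2,4,\dots,4)$ has $\chi(L)=4^g/2$ and never satisfies $(N_0)$ by \cite{Ru}. Hence Theorem \ref{thm_all} is optimal up to the value of $C_p$. It also shows that the exponent $p+3$ in Pareschi's theorem can be replaced by an absolute constant on general abelian varieties of large dimension, including the principally polarized ones:

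\begin{cor}\label{cor_five}
For every $p\geq 0$ there is $g_0$ such that $A^{5}$ satisfies $(N_p)$ for a general polarized abelian variety $(X,A)$ of any type and of dimension at least $g_0$.
\end{cor}

For type $(1,\dots,1,d)$ we have a smaller and explicit bound, together with a version for each row of the Betti table.

\begin{thm}\label{thm_cyclic}
Let $p\geq0$ and $q\geq2$ be integers. A general polarized abelian variety $(X,L)$ of dimension $g$ and type $(1,\dots,1,d)$ has $K_{i,j}(X,L)=0$ for all $i\leq p$ and $j\geq q$ if
\[
d\geq\bigl(2q(p+1)\bigr)^{2p+1}\Bigl(\frac{q}{q-1}\Bigr)^g .
\]
In particular, it satisfies $(N_p)$ if $d\geq(4p+4)^{2p+1}\,2^g$.
\end{thm}

A count of dimensions gives $K_{0,q}(X,L)\neq0$ when $d<(q/(q-1))^g$, so the dependence on $g$ is again optimal. For an arbitrary type $(d_1,\dots,d_g)$ with $d_g$ large, the base $4$ in Theorem \ref{thm_all} can be replaced by any number greater than $2$ (Corollary \ref{cor_large}). We do not determine the best constants, and the earlier bounds remain better when $g$ is small compared with $p$.

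\vspace{2mm}
We now describe the proof. As in \cite{Gr,LPP}, syzygies are controlled by the cohomology of the ideal of a union of diagonals in a power of $X$. As in \cite{I1,I2}, we filter this ideal by means of a flag of abelian subvarieties. In the range of our theorems the steps of the flag have degree only slightly larger than $2$, and the graded pieces are not all positive.

To overcome this, we start from a superspecial abelian variety $F$ in characteristic $\ell$ and consider its inseparable covers of degree $\ell^p$ which are dominated by Frobenius. They form a family over a Grassmannian, of the kind studied by L.~Moret-Bailly \cite{MB}. A flag in $F$ induces a filtration over the whole family. Since the base is irreducible, the vanishing for different pieces can be checked at \emph{different} members. For each piece we choose a member on which a factor $\ell$ of the degree is concentrated at the relevant step of the flag. The total cost $\ell^p$ does not depend on the length of the flag.

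Lifting to characteristic zero by \cite{NO} then gives a numerical criterion (Theorem \ref{thm_criterion}), which covers the types with $d_g$ large. The remaining types are obtained by gluing two abelian varieties to which the criterion applies. This step takes the place of the product decompositions used in \cite{FG,I2}.

\vspace{2mm}
Section \ref{sec_prelim} introduces the vanishing condition used throughout. Section \ref{sec_elliptic} contains a computation on powers of an elliptic curve, and Section \ref{sec_covers} applies it to inseparable covers. The criterion and Theorem \ref{thm_cyclic} are proved in Section \ref{sec_criterion}, and Theorem \ref{thm_all} in Section \ref{sec_all}.

\section{Preliminaries}\label{sec_prelim}

In this section the ground field is algebraically closed of any characteristic, unless we specify $\C$. We write $o$ for the origin of an abelian variety and $[N]$ for multiplication by $N$. The ideal of a subscheme $K\subset Y$ is denoted by $\cI_{K/Y}$, or by $\cI_K$ when $Y$ is the ambient variety. A \emph{$\Q$-polarization} on $X$ is an ample class $\xi\in\NS(X)_\Q$, and $\chi(\xi)=(\xi^g)/g!$ for $g=\dim X$.

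\subsection{$\Q$-twisted sheaves}

A coherent sheaf $\cF$ on $X$ is \emph{IT(0)} if $H^i(\cF\otimes\alpha)=0$ for all $i>0$ and $\alpha\in\Pic^0(X)$.

For an isogeny $\varphi:X'\to X$, separable or not, $\cF$ is IT(0) if and only if $\varphi^*\cF$ is. Indeed, $\varphi^*$ is surjective on $\Pic^0$, and $\varphi_*\cO_{X'}$ is a successive extension of elements of $\Pic^0(X)$. This gives the ``only if'' part. For the converse, consider the largest $i$ such that $H^i(\cF\otimes\alpha)\neq0$ for some $\alpha$.

Following \cite{JP,Ca}, for $\eta\in\NS(X)_\Q$ we say that $\cF\tw{\eta}$ is IT(0) if $[N]^*\cF\otimes M$ is IT(0), where $M$ is a line bundle of class $N^2\eta$. The following standard properties are used without further mention.
\begin{itemize}
\item IT(0) can be tested after pullback by an isogeny. It is preserved by extensions, by exterior products $\boxtimes$, and by direct image from a translate of an abelian subvariety.
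\item $\cO_X\tw{\eta}$ is IT(0) if $\eta$ is ample. Every twist of a sheaf of finite length is IT(0).
\item IT(0) is an open condition for a flat family of sheaves on an abelian scheme.
\end{itemize}

Over $\C$ we also need the weaker condition \emph{GV}, which asks that $\{\alpha\mid H^i(\cF\otimes\alpha)\neq0\}$ have codimension at least $i$ for all $i$. It extends to $\Q$-twisted sheaves in the same way.

\begin{lem}\label{lem_tensor}
On a complex abelian variety, let $\cF\tw{\eta}$ be GV and let $\cG\tw{\eta'}$ be IT(0). If $\mathcal{T}or_i(\cF,\cG)=0$ for $i>0$, then $(\cF\otimes\cG)\tw{\eta+\eta'}$ is IT(0).
\end{lem}

\begin{proof}
This is \cite[Proposition 3.1]{PP} when $\cG$ is locally free, and the same proof applies. We may assume $\eta=\eta'=0$. For $\alpha\in\Pic^0(X)$, the sheaf $\cG\otimes\alpha$ is the Fourier--Mukai transform of $\mathcal V[g]$ for a vector bundle $\mathcal V$ on $\widehat X$. Hence
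\[
H^i(X,\cF\otimes\cG\otimes\alpha)=H^{g+i}(\widehat X,\Phi(\cF)\otimes\mathcal V),
\]
where $\Phi(\cF)$ is the transform of $\cF$. The $j$-th cohomology sheaf of $\Phi(\cF)$ has support of dimension at most $g-j$. So the right-hand side vanishes for $i>0$.
\end{proof}

\subsection{The condition $(V_{m,h})$}

Let $\xi$ be a $\Q$-polarization on $X$. A rational quadratic form $Q$ in $k$ variables can be written as $\sum c_i\lambda_i^2$ with $c_i\in\Q$ and integral linear forms $\lambda_i$. Regarding $\lambda_i$ as a homomorphism $X^k\to X$, we put $Q\otimes\xi=\sum c_i\lambda_i^*\xi$. This class depends only on $Q$ and $\xi$, and it is ample if $Q$ is positive definite.

\begin{lem}\label{lem_elim}
Let $Q(y,z)$ be a rational quadratic form in $k+r$ variables such that $Q(0,z)$ is positive definite, and put $\overline Q(y)=\min_zQ(y,z)$. If $\cG\tw{\overline Q\otimes\xi}$ is IT(0) on $X^k$, then $(\cG\boxtimes\cO_{X^r})\tw{Q\otimes\xi}$ is IT(0).
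\end{lem}

\begin{proof}
The minimum is attained at $z=Ay$ for a rational matrix $A$. Take $N\geq1$ with $NA$ integral. The isogeny $(y,z)\mapsto(Ny,NAy+z)$ transforms $Q$ into $N^2\overline Q(y)+Q(0,z)$, and the sheaf into $[N]^*\cG\boxtimes\cO_{X^r}$.
\end{proof}

For a rational number $w>0$, set
\[
Q_{k,w}(y_1,\dots,y_k)=\min_x\Bigl(wx^2+\sum_{j=1}^k(x+y_j)^2\Bigr)=\sum_{j=1}^ky_j^2-\frac{(y_1+\dots+y_k)^2}{k+w}.
\]
Its eigenvalue is $w/(k+w)$ on $(1,\dots,1)$ and $1$ on the orthogonal complement. Setting one variable equal to zero gives $Q_{k-1,w+1}$, and minimizing over one variable gives $Q_{k-1,w}$. In particular,
\begin{equation}\label{eq_lower}
Q_{k,w}\geq\frac{w}{w+1}\,y_j^2\quad\text{for each } j.
\end{equation}
For $\nu>1$ we have $\min_y((x+y)^2-y^2/\nu)=-x^2/(\nu-1)$. Therefore, if $w'=w-r/(\nu-1)$ is positive, then
\begin{equation}\label{eq_shift}
\min_{y_{k+1},\dots,y_{k+r}}\Bigl(Q_{k+r,w}-\frac1\nu\sum_{j>k}y_j^2\Bigr)=Q_{k,w'},
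\end{equation}
and the form in parentheses is positive definite.

\begin{defn}
A coherent sheaf $\cG$ on $X^k$ is \emph{$w$-positive} if $\cG\tw{Q_{k,w}\otimes\xi}$ is IT(0). For an integer $m\geq0$ and a rational number $h>0$, we say that $(X,\xi)$ \emph{satisfies $(V_{m,h})$} if $\cI_o^{\boxtimes k}$ is $h$-positive for $1\leq k\leq m$.
\end{defn}

Since $Q_{k,w}$ is symmetric, we freely permute the factors of $X^k$.

\begin{lem}\label{lem_rules}
Let $\cG$ be a coherent sheaf on $X^k$.
\begin{enumerate}
\item If $\cG$ is $w$-positive, then so is $\cG\boxtimes\cO_X$.
\item If $\cG$ is $(w+1)$-positive and $\mathcal T$ is a sheaf of finite length on $X$, then $\cG\boxtimes\mathcal T$ is $w$-positive.
\item Over $\C$, a $w$-positive sheaf is $w'$-positive for all $w'\geq w$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma \ref{lem_elim}. For (2), reduce to the case where $\mathcal T$ has length one and use $Q_{k+1,w}(y,0)=Q_{k,w+1}(y)$. Part (3) follows from Lemma \ref{lem_tensor}, because $(Q_{k,w'}-Q_{k,w})\otimes\xi$ is nef and nef line bundles on abelian varieties are GV.
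\end{proof}

\begin{lem}\label{lem_koszul}
If a complex polarized abelian variety $(X,L)$ satisfies $(V_{p+1,q-1})$ for integers $p\geq0$ and $q\geq2$, then $K_{i,j}(X,L)=0$ for $i\leq p$ and $j\geq q$.
\end{lem}

\begin{proof}
Let $1\leq k\leq p+1$ and let $w\geq q-1$ be an integer. Apply Lemmas \ref{lem_rules} (3) and \ref{lem_elim}, and pass to the coordinates $x_0=x$ and $x_j=x+y_j$ on $X^{k+1}$. We find that
\[
\cI_{\Delta_{01}}\otimes\dots\otimes\cI_{\Delta_{0k}}\otimes(L^w\boxtimes L^{\boxtimes k})
\]
has no higher cohomology, where $\Delta_{0j}=\{x_0=x_j\}$.

The case $k=1$ shows that $H^0(L^w)\otimes H^0(L)\to H^0(L^{w+1})$ is surjective. Since $L^{w+1}$ is basepoint free, so is $L$. Let $M_L$ be the kernel of $H^0(L)\otimes\cO_X\to L$. The derived direct image of the displayed sheaf under $x_0$ is $M_L^{\otimes k}\otimes L^w$. Hence $H^1(M_L^{\otimes k}\otimes L^w)=0$. Finally, $K_{i,j}(X,L)=H^1(\wedge^{i+1}M_L\otimes L^{j-1})$ for $j\geq2$, and $\wedge^{i+1}M_L$ is a direct summand of $M_L^{\otimes(i+1)}$.
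\end{proof}

\subsection{Abelian subvarieties}

An abelian subvariety $Y\subset X$ has a \emph{complementary} abelian subvariety $Z$: the addition map $Y\times Z\to X$ is an isogeny which pulls $\xi$ back to the exterior sum of $\xi|_Y$ and $\xi|_Z$. We always give $Y$ the class $\xi|_Y$, and $X/Y$ the class $\bar\xi$ whose pullback to $Z$ is $\xi|_Z$. Then $\chi(\xi)=\chi(\xi|_Y)\chi(\bar\xi)$.

\begin{lem}\label{lem_split}
Let $Y,Z\subset X$ be complementary, and let $\rho:X\to X/Y$ be the projection.
\begin{enumerate}
\item Let $\cF$ be a sheaf on $Y^a\times Z^b\times X^c$ whose pullback to $Y^{a+c}\times Z^{b+c}$ is $\cF_Y\boxtimes\cF_Z$. If $\cF_Y$ is $(w+b)$-positive and $\cF_Z$ is $(w+a)$-positive, then $\cF$ is $w$-positive as a sheaf on $X^{a+b+c}$.
\item If $Y$ satisfies $(V_{u,h})$ and $\cG$ is an $(h+u)$-positive sheaf on $(X/Y)^r$, then $\cI_{o/Y}^{\boxtimes u}\boxtimes(\rho^r)^*\cG$ is $h$-positive.
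\end{enumerate}
\end{lem}

\begin{proof}
The pullback of $Q_{a+b+c,w}\otimes\xi$ is the exterior sum of $Q_{a+c,w+b}\otimes\xi|_Y$ and $Q_{b+c,w+a}\otimes\xi|_Z$. This proves (1). For (2), take $(a,b,c)=(u,0,r)$ and use Lemma \ref{lem_rules} (1).
\end{proof}

A \emph{flag} in $X$ is a chain of abelian subvarieties $0=X_0\subset X_1\subset\dots\subset X_g=X$ with $\dim X_i=i$. Its \emph{slopes} are the numbers $\chi(\xi|_{X_i})/\chi(\xi|_{X_{i-1}})$, that is, the degrees of the induced classes on the curves $X_i/X_{i-1}$.

\begin{cor}\label{cor_step}
Let $Y\subset X$ be an abelian subvariety of codimension one which satisfies $(V_{m,h})$. If $\chi(\xi)/\chi(\xi|_Y)>(m+h)/h$, then $X$ satisfies $(V_{m,h})$. In particular, $(V_{m,h})$ holds if $X$ has a flag whose slopes all exceed $(m+h)/h$.
\end{cor}

\begin{proof}
Put $\mu=\chi(\xi)/\chi(\xi|_Y)$ and let $k\leq m$. The inclusion $\cI_Y\subset\cI_o$ filters $\cI_o^{\boxtimes k}$ by the sheaves $\cI_{o/Y}^{\boxtimes u}\boxtimes(\rho^r)^*\cO(-o)^{\boxtimes r}$ with $u+r=k$. The form $\mu Q_{r,h+u}-\sum y_j^2$ is positive definite, since $\mu>(h+k)/(h+u)$. So Lemma \ref{lem_split} (2) applies.
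\end{proof}

Over $\C$, the threshold $\beta$ extends to $\Q$-polarizations by homogeneity. We use three facts about it, for rational $t>0$. First, $\beta(\xi)\leq t$ if and only if $\cI_o\tw{t\xi}$ is GV. Second, this is an open condition in families. Third, it holds if $X$ has a flag whose slopes are all at least $1/t$. See \cite[Remark 2.2, Lemma 2.3, Theorem 3.1]{I1}.

\section{A vanishing on powers of an elliptic curve}\label{sec_elliptic}

The following notation is used in Sections \ref{sec_elliptic}--\ref{sec_criterion}.

\begin{sett}\label{sett}
Fix an integer $m\geq1$ and a rational number $h>0$. Put
\[
\theta=\frac{h+1}{h},\qquad n=\lceil h\rceil+1,\qquad \ell_0(m,h)=m\Bigl(\frac1n-\frac1{h+2}\Bigr)^{-1},
\]
and let $\ell\geq\ell_0(m,h)$ be a prime number.
\end{sett}

We have $h+1\leq n<h+2$, and hence $\ell\geq mn(h+2)>n^2$. If $h$ is an integer, then $\ell_0(m,h)=m(h+1)(h+2)$.

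In this section $E$ is an elliptic curve over $\Fl$. We identify a quadratic form $Q$ with the class $Q\otimes\cO_E(o)$. Define a sheaf on $E^k$ by
\[
\cN_k=\ker\Bigl(\cO(-o)^{\boxtimes k}\longrightarrow\bigl(\cO(-o)/\cO(-\ell o)\bigr)^{\boxtimes k}\Bigr).
\]
In local coordinates $t_j$ at the origin, it is the ideal $t_1\cdots t_k\,(t_1^{\ell-1},\dots,t_k^{\ell-1})$.

\begin{prop}\label{prop_key}
Let $1\leq k\leq m$, and let $w\geq h$ and $\nu>\ell\theta$ be rational. Then $\cN_k\tw{\nu Q_{k,w}}$ is IT(0).
\end{prop}

It is essential that $\nu/\ell$ may be arbitrarily close to $\theta$ while $\ell$ stays fixed. The main case is $k=2$. There we use an explicit analogue, on $E^2$, of the semihomogeneous resolutions of $\cI_o$ considered in \cite{Ro,I3}.

Recall from \cite{At,Od} that semistability of bundles on $E$ is preserved by pullback along isogenies, and that a semistable bundle of integral slope is a successive extension of line bundles of that degree. Put
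\[
\Psi=y_1^2-\frac2n\,y_1y_2+y_2^2,\qquad\Psi'=y_1^2+\frac{(y_1-ny_2)^2}{n^2-1},
\]
and let $\Gamma_i=\{y_i=o\}\subset E^2$.

\begin{lem}\label{lem_resolution}
There is an exact sequence $0\to\cU\to\cE\xrightarrow{\tau}\cO_{E^2}$, with $\cU$ and $\cE$ locally free, such that
\begin{enumerate}
\item the support of the cokernel of $\tau$ is exactly the origin;
\item $[n]^*\cE$ is a direct sum of line bundles of class $-n^2\Psi$;
\item if $n^2-1$ divides $N$, then $[N]^*\cU$ is a successive extension of line bundles of class $-N^2\Psi'$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the \'etale isogeny $\varphi:E^2\to E^2$, $(x,y)\mapsto(nx,y)$, and the reduced divisor
\[
G=\Delta+(E[n]\setminus\{o\})\times E
\]
on its source, where $\Delta$ is the diagonal. Let $\cE=\varphi_*\cO(-G)$, let $\tau$ be the trace map, and let $\cU=\ker\tau$.

The fiber of $\varphi$ over the origin is contained in $G$, and no other fiber is. This gives (1). The class of $G$ is $(x-y)^2+(n^2-1)x^2=\varphi^*\Psi$. The bundle $\varphi^*\cE$ is a direct sum of translates of $\cO(-G)$, and $[n]$ factors through $\varphi$. This gives (2).

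The divisor $\varphi^{-1}(\Gamma_1)$ is a disjoint union of $n^2$ copies of $\Gamma_1$. A function of trace zero which vanishes on all but one of them vanishes on the remaining one as well. Hence $\cU=\cU'(-\Gamma_1)$, where $\cU'\subset\varphi_*\cO$ consists of the functions of trace zero which vanish on $\Delta$.

Let $\lambda:E^2\to E$ be the flat map $y_1-ny_2$. The map $(x,y)\mapsto x-y$ identifies $\varphi$ with the base change of $[n]:E\to E$ along $\lambda$, and $\Delta$ with the inverse image of $o$. Thus $\cU'=\lambda^*\cB$, where $\cB\subset[n]_*\cO_E$ consists of the functions of trace zero which vanish at $o$.

The trace zero part of $[n]_*\cO_E$ is the direct sum of the $n^2-1$ nontrivial $n$-torsion line bundles, and evaluation at $o$ is nonzero on each of them. A subsheaf of this direct sum has degree at most zero, with equality only for a partial sum. Therefore $\deg\cB=-1$, and every nonzero subsheaf of $\cB$ has degree at most $-1$. So $\cB$ is semistable of slope $-1/(n^2-1)$, and (3) follows.
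\end{proof}

\begin{lem}\label{lem_surface}
Let $Q$ be a rational quadratic form in two variables. Assume that $Q-\ell\Psi-y_1^2-y_2^2$ is positive definite and that $Q(1,-1)>2\ell n/(n-1)$. Then $\cN_2\tw{Q}$ is IT(0).
\end{lem}

\begin{proof}
Apply Lemma \ref{lem_resolution} to the Frobenius twist $E^{(\ell)}$, and pull the sequence back by the Frobenius isogeny $f:E^2\to(E^{(\ell)})^2$. Pullback by $f$ multiplies quadratic forms by $\ell$. The image of $f^*\tau$ is an ideal of finite colength contained in $(t_1^\ell,t_2^\ell)$.

Put $\Gamma=\Gamma_1+\Gamma_2$, and let $\cE'\subset f^*\cE$ be the inverse image of $\cO(-\Gamma)$. Since $\cN_2=(t_1^\ell,t_2^\ell)\cap\cO(-\Gamma)$, we have an exact sequence
\begin{equation}\label{eq_surface}
0\to f^*\cU\to\cE'\to\cN'\to0,
\end{equation}
where $\cN'\subset\cN_2$ has finite colength.

We first show that $\cE'\tw{Q}$ is IT(0). Its subsheaf $f^*\cE(-\Gamma)\tw{Q}$ is IT(0) by the first assumption and Lemma \ref{lem_resolution} (2). The bundle $f^*\cE|_{\Gamma_i}$ is semistable of slope $-\ell$, and $f^*\tau$ maps it nontrivially to $\cO_{\Gamma_i}(-\ell o)$. So the kernel $\cK_i$ of this map is semistable of slope $-\ell$. The quotient
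\[
\cE'/f^*\cE(-\Gamma)=\ker(f^*\cE|_\Gamma\to\cO_\Gamma)
\]
contains $\cK_1(-o)\oplus\cK_2(-o)$ with finite colength. By the first assumption, $Q$ has degree greater than $\ell+1$ on $\Gamma_i$. Hence $\cK_i(-o)\tw{Q}$ is IT(0), and so is $\cE'\tw{Q}$.

Next, $\Psi'(1,-1)=2n/(n-1)$. So $Q-\ell\Psi'$ has positive degree on the antidiagonal, which is a nef curve. By Serre duality, a line bundle with positive degree on a nef curve has no $H^2$. By Lemma \ref{lem_resolution} (3), we get $H^2([N]^*f^*\cU\otimes M)=0$ for sufficiently divisible $N$ and every line bundle $M$ of class $N^2Q$. Now \eqref{eq_surface} shows that $\cN'\tw{Q}$ is IT(0), and hence so is $\cN_2\tw{Q}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_key}]
For $k=1$ we have $\cN_1=\cO(-\ell o)$ and $\nu w/(w+1)>\ell$. So assume $k\geq2$. The subsheaves $\cN^{(j)}=\cN_j\boxtimes\cO(-o)^{\boxtimes(k-j)}$ form a filtration $\cN^{(2)}\subset\dots\subset\cN^{(k)}=\cN_k$.

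For $j\geq3$ we have
\[
\cN^{(j)}/\cN^{(j-1)}=\bigl(\cO(-o)/\cO(-\ell o)\bigr)^{\boxtimes(j-1)}\boxtimes\cO(-\ell o)\boxtimes\cO(-o)^{\boxtimes(k-j)}.
\]
By Lemma \ref{lem_rules} (2), its twist by $\nu Q_{k,w}$ is IT(0) provided that
\[
\nu Q_{k-j+1,\,w+j-1}(y_j,\dots,y_k)-\ell y_j^2-\sum_{i>j}y_i^2
\]
is positive definite. This follows from \eqref{eq_lower}, since $w+j-1\geq h+1$ and
\[
\nu\,\frac{h+1}{h+2}>\ell+\frac{\ell}{h(h+2)}\geq\ell+m .
\]

It remains to treat $\cN^{(2)}$. Put $w'=w-(k-2)/(\nu-1)$. Since $\nu-1>\ell/h$, we have $w'\geq h(1-(k-2)/\ell)>0$. By \eqref{eq_shift} and Lemma \ref{lem_elim}, it is enough to check the assumptions of Lemma \ref{lem_surface} for $Q=\nu Q_{2,w'}$.

Both $Q$ and $\Psi$ are diagonal in the basis $(1,1)$, $(1,-1)$. The corresponding eigenvalues of $\Psi$ are $1-1/n$ and $1+1/n$. Those of $Q$ are
\[
\frac{\nu w'}{w'+2}>\frac{h+1}{h+2}(\ell-k+2)\geq\ell\Bigl(1-\frac1{h+2}\Bigr)-(k-2)\geq\ell\Bigl(1-\frac1n\Bigr)+2
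\]
and
\[
\nu>\ell\theta\geq\frac{\ell n}{n-1}\geq\ell\Bigl(1+\frac1n\Bigr)+1 .
\]
The last inequality in the first line uses $\ell\geq\ell_0(m,h)$, and the last one in the second line uses $\ell>n^2$. Both assumptions of Lemma \ref{lem_surface} follow.
\end{proof}

\section{Inseparable covers of superspecial abelian varieties}\label{sec_covers}

We continue to work over $\Fl$. Let $F$ be a superspecial abelian variety of dimension $g$. This means that the kernel of its Frobenius isogeny is isomorphic to $\alpha_\ell^g$. Abelian subvarieties of $F$ have the same property.

Write $F=\widetilde F^{(\ell)}$, let $\widetilde F\to F$ be the Frobenius isogeny, and put $T=\Lie\widetilde F$. Every linear subspace $W\subset T$ is the Lie algebra of a unique subgroup scheme $\alpha_W$ of the kernel of this isogeny. We obtain an isogeny
\[
\pi_W:X_W=\widetilde F/\alpha_W\longrightarrow F
\]
of degree $\ell^e$, where $e$ is the codimension of $W$. Let $\mathbb G$ be the Grassmannian of subspaces of codimension $e$. Applying the construction to the tautological subbundle, as in \cite{MB}, we get an abelian scheme $\mathcal X\to\mathbb G$ with fibers $X_W$ and a finite flat isogeny $\pi:\mathcal X\to F\times\mathbb G$.

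\begin{thm}\label{thm_cover}
In Setting \ref{sett}, let $\xi$ be a $\Q$-polarization on a superspecial abelian variety $F$ of dimension $g$. Assume that $F$ has a flag whose slopes all exceed $\theta$. Then $(X_W,\pi_W^*\xi)$ satisfies $(V_{m,h})$ for a general subspace $W\subset T$ of codimension $\min\{m-1,g\}$.
\end{thm}

\begin{proof}
If $m=1$, then $X_W=F$ and Corollary \ref{cor_step} applies. If $g\leq m-1$, then $X_W=\widetilde F$. The corresponding flag in $\widetilde F$ has slopes greater than $\ell\theta\geq(m+h)/h$, so Corollary \ref{cor_step} applies again.

Assume now that $2\leq m\leq g$. We use induction on $g$, noting that Setting \ref{sett} remains valid when $m$ is decreased. Let $F'\subset F$ be the member of the flag of codimension one. Let $\widetilde F'\subset\widetilde F$ be the corresponding subvariety, and put $T'=\Lie\widetilde F'$. Let $Y_W=\pi_W^{-1}(F')$ be the scheme-theoretic inverse image.

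Fix $1\leq k\leq m$, and define $\cK_W$ by the exact sequence
\begin{equation}\label{eq_main}
0\to\cK_W\to\cI_{o/X_W}^{\boxtimes k}\to\cI_{o/Y_W}^{\boxtimes k}\to0
\end{equation}
on $X_W^k$. The schemes $\mathcal X$ and $\pi^{-1}(F'\times\mathbb G)$ and their zero sections are flat over $\mathbb G$. Hence \eqref{eq_main} is the fiber over $W$ of an exact sequence of sheaves which are flat over $\mathbb G$. Since $\mathbb G$ is irreducible, it suffices to show that each of the two outer terms is $h$-positive for \emph{some} $W$.

\begin{claim}
The sheaf $\cI_{o/Y_W}^{\boxtimes k}$ is $h$-positive for some $W\not\subset T'$.
\end{claim}

\begin{proof}
Take a general subspace $W'\subset T'$ of codimension $m-1$, and take $W\in\mathbb G$ with $W\cap T'=W'$. Then $\widetilde F'/\alpha_{W'}$ is a closed subscheme of $Y_W$. Both are finite and flat of degree $\ell^{m-1}$ over $F'$, so they are equal. The claim follows from the induction hypothesis for $F'$.
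\end{proof}

\begin{claim}
The sheaf $\cK_W$ is $h$-positive for some $W\subset T'$.
\end{claim}

\begin{proof}
Take a general subspace $W\subset T'$ of codimension $m-2$ in $T'$, so that $W\in\mathbb G$. By the induction hypothesis for $F'$ and $m-1$, the abelian subvariety $Y=\widetilde F'/\alpha_W$ of $X_W$ satisfies $(V_{m-1,h})$. Let
\[
\rho:X_W\to E=X_W/Y=\widetilde F/\widetilde F'
\]
be the projection. The induced class on $E$ has degree
\[
\nu=\frac{\ell^{m-1}\chi(\xi)}{\ell^{m-2}\chi(\xi|_{F'})}>\ell\theta .
\]
The natural map $E\to F/F'$ is the Frobenius isogeny. Therefore
\[
\cI_{Y}=\rho^*\cO(-o),\qquad\cI_{Y_W}=\rho^*\cO(-\ell o).
\]

Filter $\cI_o$ by its subsheaf $\cI_Y$, and filter $\cI_{o/Y_W}=\cI_o/\cI_{Y_W}$ by its subsheaf $\cI_Y/\cI_{Y_W}$. In both cases the quotient is $\cI_{o/Y}$. On the graded pieces of the product filtrations, the surjection in \eqref{eq_main} induces the surjections
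\[
\cI_{o/Y}^{\boxtimes u}\boxtimes\cI_Y^{\boxtimes r}\longrightarrow\cI_{o/Y}^{\boxtimes u}\boxtimes(\cI_Y/\cI_{Y_W})^{\boxtimes r}\qquad(u+r=k).
\]
For $r=0$ this map is an isomorphism. Since $\rho$ is flat, it follows that $\cK_W$ is a successive extension of the sheaves
\[
\cI_{o/Y}^{\boxtimes u}\boxtimes(\rho^r)^*\cN_r\qquad(u+r=k,\ r\geq1).
\]
Here $u\leq m-1$, so $Y$ satisfies $(V_{u,h})$. The sheaf $\cN_r$ is $(h+u)$-positive by Proposition \ref{prop_key}. We conclude by Lemma \ref{lem_split} (2).
\end{proof}

By the two claims, the middle term of \eqref{eq_main} is $h$-positive for general $W$. As this holds for each $k\leq m$, the theorem is proved.
\end{proof}

\section{A numerical criterion}\label{sec_criterion}

We return to complex abelian varieties. A \emph{lattice} will mean a free $\Z$-module of finite rank with a nondegenerate alternating form with values in $\Q$. For any sequence $D=(d_1,\dots,d_g)$ of positive rational numbers, let $\Lambda(D)$ be the orthogonal sum of the planes $\Z a_i\oplus\Z b_i$ with $(a_i,b_i)=d_i$. Its Pfaffian is $\Pf\Lambda(D)=d_1\cdots d_g$.

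We say that $(X,\xi)$ is \emph{of type $D$} if $H_1(X,\Z)$, with the form given by $\xi$, is isomorphic to $\Lambda(D)$. Unlike an ordinary polarization type, $D$ need not satisfy any divisibility condition, and its entries may be permuted. We say that \emph{$D$ satisfies $(V_{m,h})$} if some $(X,\xi)$ of type $D$ does. In that case a general one does too, because the moduli space is irreducible.

Sublattices are assumed to be primitive and nondegenerate. The quotient by a sublattice is a lattice via orthogonal projection. Given a chain of sublattices, we can choose polarized complex structures on the successive quotients independently. Their orthogonal sum defines an abelian variety with a corresponding chain of abelian subvarieties. In particular, a flag $(\Lambda_i)$ of sublattices of rank $2i$ gives a flag of abelian subvarieties with slopes $\Pf\Lambda_i/\Pf\Lambda_{i-1}$.

For $t>0$, put
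\[
\sigma_t(D)=\sum_{i=1}^g\prod_{j=i}^g\frac{t}{d_j}=\frac{t}{d_g}+\frac{t^2}{d_{g-1}d_g}+\dots+\frac{t^g}{d_1\cdots d_g}.
\]
With the value $0$ for the empty sequence, we have
\begin{equation}\label{eq_recursion}
\sigma_t(d_1,\dots,d_i)=\frac t{d_i}\bigl(1+\sigma_t(d_1,\dots,d_{i-1})\bigr).
\end{equation}
The next lemma generalizes the construction of flags in \cite[Section 4]{I2}.

\begin{lem}\label{lem_flags}
Let $D=(d_1,\dots,d_g)$ be a sequence of positive rational numbers, and let $t>0$.
\begin{enumerate}
\item For $u,v\in\Q_{>0}$ and an integer $M\geq1$, the lattice $\Lambda(u,v)$ has a sublattice $\Lambda(uM)$ with quotient $\Lambda(v/M)$.
\item For any positive integers $M_0,\dots,M_g$ with $M_0=M_g=1$, the lattice $\Lambda(D)$ has a flag with slopes $d_iM_i/M_{i-1}$.
\item There are positive integers $M_0=1,M_1,\dots,M_g$ such that
\[
d_iM_i/M_{i-1}>t,\qquad M_i\leq1+\sigma_t(d_1,\dots,d_i)\qquad(1\leq i\leq g).
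\]
They can be chosen prime to $\ell$ if the upper bound is doubled.
\item If $\sigma_t(D)<1$, then $\Lambda(D)$ has a flag whose slopes all exceed $t$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the theory of elementary divisors, $\Lambda(u,v)\cong\Lambda(u',v')$ with $u'\Z=u\Z+v\Z$. In the latter lattice, take the span of $a_1$ and $(uM/u')b_1+a_2$. The quotient is determined by its Pfaffian.

(2) Apply (1) to $\Lambda(d_1,d_2)$ with $M=M_1$. The quotient of $\Lambda(D)$ is $\Lambda(d_2/M_1,d_3,\dots,d_g)$. Continue with $M_2$, and so on.

(3) Let $M_i$ be the least integer, respectively the least integer prime to $\ell$, which exceeds $tM_{i-1}/d_i$. It exceeds this number by at most $1$, respectively $2$. The bounds follow from \eqref{eq_recursion} by induction.

(4) In this case (3) gives $M_g=1$, so (2) applies.
\end{proof}

We use the lifting theorem of Mumford, Norman and Oort \cite[Corollary 3.2]{NO}: every polarized abelian variety over $\Fl$ is the special fiber of a polarized abelian scheme over a noetherian local domain of characteristic zero. The polarization is allowed to be inseparable.

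\begin{lem}\label{lem_lift}
In Setting \ref{sett}, assume that $d_1,\dots,d_g$ are $\ell$-adic units, and that $\Lambda(d_1,\dots,d_g)$ has a flag whose slopes are $\ell$-adic units greater than $\theta$. Then there are integers $e_i\geq0$ with $\sum e_i\leq m-1$ such that $(d_1\ell^{e_1},\dots,d_g\ell^{e_g})$ satisfies $(V_{m,h})$.
\end{lem}

\begin{proof}
Choose a positive integer $c$ prime to $\ell$ such that $\Lambda=\Lambda(cd_1,\dots,cd_g)$ is integral, and let $(\Lambda_i)$ be the given flag in $\Lambda$. Each $\Lambda_i$ is unimodular over $\Z_{(\ell)}$. Hence the subgroup
\[
\Lambda'=\bigoplus_{i=1}^g(\Lambda_i\cap\Lambda_{i-1}^\perp)\cong\Lambda(n_1,\dots,n_g)
\]
has index prime to $\ell$ in $\Lambda$, and the integers $n_i$ are prime to $\ell$.

Let $E$ be a supersingular elliptic curve over $\Fl$, and put $L'=\cO(n_1o)\boxtimes\dots\boxtimes\cO(n_go)$. The kernel of this polarization is $K(L')=\prod E[n_i]$. Identify it with $\Lambda'^\vee/\Lambda'$, factor by factor and compatibly with the alternating pairings. The subgroup $H=\Lambda/\Lambda'$ is isotropic. By \cite[\S23]{Mu}, $L'$ descends to a line bundle $L$ on $F=E^g/H$, and
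\[
K(L)=H^\perp/H\cong\Lambda^\vee/\Lambda .
\]
Since $H$ is \'etale, $F$ is superspecial. The image $F_i$ of $E^i\times\{o\}$ satisfies
\[
\chi(L|_{F_i})=\frac{n_1\cdots n_i}{[\Lambda_i:\Lambda_i\cap\Lambda']}=\Pf\Lambda_i .
\]
So Theorem \ref{thm_cover} applies to $(F,\frac1cL)$. It gives an isogeny $\pi:X\to F$ of degree $\ell^e$, with $e\leq m-1$, such that $(X,\frac1c\pi^*L)$ satisfies $(V_{m,h})$.

Lift $X$ with the polarization $\pi^*L$ to characteristic zero. Since $(V_{m,h})$ is an open condition, the generic fiber gives a complex polarized abelian variety $(X_1,L_1)$ such that $(X_1,\frac1cL_1)$ satisfies $(V_{m,h})$. The kernel of the polarization is finite and flat over the base, and its prime-to-$\ell$ part is \'etale. Therefore
\[
K(L_1)\cong\Lambda^\vee/\Lambda\oplus\bigoplus_{i=1}^g(\Z/\ell^{e_i}\Z)^{\oplus2}
\]
for some $e_i\geq0$ with $\sum e_i=e$. The group $K(L_1)$ determines the type of $L_1$, which is thus $(cd_1\ell^{e_1},\dots,cd_g\ell^{e_g})$.
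\end{proof}

We have no control over the individual exponents $e_i$. This does not matter, because they can be absorbed by $m$ further dimensions.

\begin{thm}\label{thm_criterion}
In Setting \ref{sett}, let $D=(d_1,\dots,d_g)$ be a sequence of positive rational numbers such that $d_1,\dots,d_{g-1}$ are $\ell$-adic units. If
\[
2\,m^m\ell^{m-1}\,\sigma_\theta(D)<1,
\]
then $D$ satisfies $(V_{m,h})$.
\end{thm}

\begin{proof}
Put $\kappa=(m+h)/h$. Since $1\leq\kappa/\theta\leq m$, we have $\sigma_\kappa\leq m^m\sigma_\theta$ for sequences of length at most $m$. If $g\leq m$, the theorem therefore follows from Lemma \ref{lem_flags} (4) and Corollary \ref{cor_step}.

Assume $s=g-m\geq1$. By Lemma \ref{lem_flags} (3), there are positive integers $M_0=1,M_1,\dots,M_s$ prime to $\ell$ with
\[
d_iM_i/M_{i-1}>\theta,\qquad M_s\leq2\bigl(1+\sigma_\theta(d_1,\dots,d_s)\bigr).
\]
By Lemma \ref{lem_flags} (2), the lattice $\Lambda(d_1,\dots,d_{s-1},d_sM_s)$ has a flag with slopes $d_iM_i/M_{i-1}$. By Lemma \ref{lem_lift}, a sequence of the form
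\[
D'=(d_1\ell^{e_1},\dots,d_{s-1}\ell^{e_{s-1}},d_sM_s\ell^{e_s}),\qquad\sum e_i\leq m-1,
\]
satisfies $(V_{m,h})$.

Pair the index $s$ with $s+1$. There are at most $m-1$ indices $i<s$ with $e_i>0$, and we pair them with distinct indices among $s+2,\dots,g$. Apply Lemma \ref{lem_flags} (1) to each pair. This realizes $\Lambda(D')$ as a sublattice of $\Lambda(D)$ with quotient $\Lambda(D'')$, where
\[
D''=\Bigl(\frac{d_{s+1}}{M_s\ell^{f_1}},\frac{d_{s+2}}{\ell^{f_2}},\dots,\frac{d_g}{\ell^{f_m}}\Bigr),\qquad f_j\geq0,\quad\sum f_j\leq m-1 .
\]
The bound on $M_s$ gives
\[
\sigma_\theta(D'')\leq\ell^{m-1}\Bigl(M_s\prod_{j=s+1}^g\frac\theta{d_j}+\sum_{i=s+2}^g\prod_{j=i}^g\frac\theta{d_j}\Bigr)\leq2\,\ell^{m-1}\sigma_\theta(D).
\]
Hence $\sigma_\kappa(D'')<1$, and $\Lambda(D'')$ has a flag whose slopes all exceed $\kappa$.

We obtain an abelian variety $X$ of type $D$ with a chain $X_s\subset X_{s+1}\subset\dots\subset X_g=X$, in which $X_s$ is general of type $D'$ and each step has slope greater than $\kappa$. Applying Corollary \ref{cor_step} to each step finishes the proof.
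\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cyclic}]
Take $m=p+1$ and $h=q-1$, so that $\theta=q/(q-1)$ and $\ell_0(m,h)=mq(q+1)$. By Bertrand's postulate, we can choose the prime $\ell$ with $\ell\leq2mq(q+1)\leq4mq^2$. For $D=(1,\dots,1,d)$ we have
\[
\sigma_\theta(D)=\frac{\theta+\dots+\theta^g}{d}<\frac{q\,\theta^g}{d}.
\]
Thus Theorem \ref{thm_criterion} applies when
\[
d\geq2q\,m^m(4mq^2)^{m-1}\theta^g=(2qm)^{2m-1}\theta^g .
\]
We conclude by Lemma \ref{lem_koszul}.
\end{proof}

\begin{cor}\label{cor_large}
For an integer $p\geq0$ and a real number $t>2$, there is a constant $B(p,t)$ with the following property. A polarization type $d_1|d_2|\cdots|d_g$ with $d_1\cdots d_g\geq t^g$ and $d_g\geq B(p,t)$ satisfies $(V_{p+1,1})$. Hence a general polarized abelian variety of this type satisfies $(N_p)$.
\end{cor}

\begin{proof}
Choose $0<\varepsilon<1$ with $t^{1-\varepsilon}>2$. The product of the last $j$ entries of the type $D$ is at least $\max\{d_g,t^j\}\geq d_g^{\varepsilon}t^{(1-\varepsilon)j}$. Hence $\sigma_2(D)=O(d_g^{-\varepsilon})$.

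Let $\ell$ be the least prime which is at least $\ell_0(p+1,1)$ and does not divide $d_g$. Chebyshev's lower bound for the product of the primes less than $\ell$ gives $\ell=O(\log d_g)$. The implied constants depend only on $p$ and $t$. So Theorem \ref{thm_criterion} applies when $d_g$ is large.
\end{proof}

\begin{rem}\label{rem_sharp}
We add two comments on the sharpness of Theorem \ref{thm_cyclic}.

(1) Suppose that $L$ satisfies $(N_p)$ and that $d=\chi(L)>p$. The first map in the complex defining $K_{p,2}(X,L)$ kills $\wedge^{p+2}H^0(L)$. Counting dimensions, we get
\[
2^g\leq\frac{(d-p)(d+1)}{(p+2)d}+\frac{p\,3^g}{d-p+1}.
\]
Since $(N_0)$ implies $d\geq2^{g+1}-1$, it follows that $d\geq(p+2-o(1))2^g$ as $g\to\infty$. So the constant has to grow with $p$.

(2) Fix $p\geq0$, $q\geq2$ and a real number $t$ with $(q+1)/q<t<q/(q-1)$. Let $(X,L)$ be general of type $(1,\dots,1,\lfloor t^g\rfloor)$, with $g$ large. Then $K_{p,j}(X,L)=0$ for $j>q$ by Theorem \ref{thm_cyclic}. On the other hand $K_{p,q}(X,L)\neq0$, since the middle term of its defining complex has larger dimension than the two outer terms together. Thus the last nonzero entry in the $p$-th column of the Betti table lies exactly in row $q$.
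\end{rem}

\section{Arbitrary types}\label{sec_all}

Theorem \ref{thm_criterion} requires $d_g$ to be large, so it does not apply to a type such as $(5,\dots,5)$. However, an abelian variety of such a type can contain two complementary abelian subvarieties to which it does apply. The next proposition lets us use this by induction on $m$.

\begin{prop}\label{prop_glue}
Let $(X,\xi)$ be a complex $\Q$-polarized abelian variety with complementary abelian subvarieties $Y$ and $Z$. Let $m\geq1$, let $\mu>2$ be rational, and put $h=1-1/(\mu-1)$. Assume that
\begin{enumerate}
\item[(a)] $Y$ satisfies $(V_{m,1})$;
\item[(b)] $X/Z$ satisfies $(V_{m-1,1})$;
\item[(c)] $Z$ satisfies $(V_{m-1,h})$;
\item[(d)] $\beta(X/Y,\bar\xi)\leq1/\mu$.
\end{enumerate}
Then $X$ satisfies $(V_{m,1})$.
\end{prop}

\begin{proof}
Let $1\leq k\leq m$ and put $K=Y\cap Z$. Restricting the factors of $\cI_o^{\boxtimes k}$ to $Y$ one after another, we get a filtration whose graded pieces are $\cI_{o/Y}^{\boxtimes k}$ and
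\[
\cI_{o/Y}^{\boxtimes a}\boxtimes\cI_Y\boxtimes\cI_o^{\boxtimes(k-1-a)}\qquad(0\leq a\leq k-1).
\]
The first piece is $1$-positive by (a). In the other pieces, filter each factor $\cI_o$ by $\cI_Z$. We are reduced to the sheaves
\[
\cF=\cI_{o/Y}^{\boxtimes a}\boxtimes\cI_Y\boxtimes\cI_Z^{\boxtimes v}\boxtimes\cI_{o/Z}^{\boxtimes u}\qquad(a+v+u=k-1).
\]
Under the addition map $Y\times Z\to X$, the inverse images of $Y$ and $Z$ are $Y\times K$ and $K\times Z$. So $\cF$ pulls back to $\cF_Y\boxtimes\cF_Z$, where
\[
\cF_Y=\cI_{o/Y}^{\boxtimes a}\boxtimes\cO_Y\boxtimes\cI_{K/Y}^{\boxtimes v},\qquad
\cF_Z=\cI_{K/Z}\boxtimes\cO_Z^{\boxtimes v}\boxtimes\cI_{o/Z}^{\boxtimes u}.
\]
By Lemmas \ref{lem_split} (1) and \ref{lem_rules} (3), it suffices to show that $\cF_Y$ and $\cF_Z$ are $1$-positive.

The ideal $\cI_{K/Y}$ is the pullback of $\cI_o$ by the isogeny $Y\to X/Z$. By (b), $\cI_{K/Y}^{\boxtimes r}$ is $1$-positive for $r\leq m-1$. Since $\cI_{K/Y}\subset\cI_{o/Y}$ has finite colength and $a+v\leq m-1$, Lemma \ref{lem_rules} shows that $\cF_Y$ is $1$-positive.

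For $\cF_Z$ we may assume $v=0$, by Lemma \ref{lem_rules} (1). Let $y_0,\dots,y_u$ be the coordinates on $Z^{u+1}$. By (d),
\[
(\cI_{K/Z}\boxtimes\cO_{Z^u})\tw{(y_0^2/\mu)\otimes\xi|_Z}
\]
is GV. By (c), \eqref{eq_shift} and Lemma \ref{lem_elim},
\[
(\cO_Z\boxtimes\cI_{o/Z}^{\boxtimes u})\tw{(Q_{u+1,1}-y_0^2/\mu)\otimes\xi|_Z}
\]
is IT(0). The two sheaves are pulled back from different factors, so they have no higher $\mathcal{T}or$. By Lemma \ref{lem_tensor}, their tensor product $\cF_Z$ is $1$-positive.
\end{proof}

For $D=(d_1,\dots,d_g)$, put $e(D)=d_1\cdots d_g/4^g$.

\begin{prop}\label{prop_bounded}
Let $S\subset\Q_{>0}$ be a finite set which does not contain both $4$ and $5$, and whose elements greater than $4$ are integers. For every $m\geq0$ there is a constant $C(S,m)$ such that every sequence $D$ with entries in $S$ and $e(D)\geq C(S,m)$ satisfies $(V_{m,1})$.
\end{prop}

\begin{proof}
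We use induction on $m$, for all $S$ simultaneously. The condition $(V_{0,1})$ is empty, so let $m\geq1$. Put
\[
(\mu,h,\theta)=\begin{cases}(5/2,\ 1/3,\ 4)&\text{if }5\in S,\\ (3,\ 1/2,\ 3)&\text{if }5\notin S.\end{cases}
\]
In both cases $h=1-1/(\mu-1)$ and $\theta=(h+1)/h$, and every element of $S$ greater than $4$ is at least $2\mu$.

If a nondecreasing sequence $D_0$ of positive rational numbers has $e(D_0)\geq1$, then the product of its last $j$ entries is at least $4^j$. Hence
\begin{equation}\label{eq_three}
\sigma_3(D_0)\leq\sum_{j\geq1}(3/4)^j=3 .
\end{equation}

\begin{claim}\label{claim_bound}
There is a constant $A$, depending only on $S$, such that $\sigma_\theta(D_0)\leq A$ for every nondecreasing sequence $D_0$ with entries in $S$ and $e(D_0)\geq1$.
\end{claim}

\begin{proof}
By \eqref{eq_three}, we may assume $5\in S$. Then $4\notin S$, so there is $r>1$ such that each $d\in S$ satisfies $d/4\geq r$ or $d/4\leq1/r$. Write $D_0=(d_1,\dots,d_s)$, and consider the term $\prod_{j\geq i}(4/d_j)$ of $\sigma_4(D_0)$. If $d_i>4$, it is at most $r^{-(s-i+1)}$. If $d_i<4$, it equals $e(D_0)^{-1}\prod_{j<i}(d_j/4)$, which is at most $r^{-(i-1)}$. So we can take $A=2r/(r-1)$.
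\end{proof}

Fix a prime $\ell\geq\ell_0(m,h)$ such that all elements of $S$ are $\ell$-adic units. Then fix an integer $N$ with
\[
N>\max S,\qquad N>2\,m^m\ell^{m-1}(1+A).
\]

If $e(D)$ is large, then some $c\in S$ with $c\geq2\mu$ occurs at least four times in $D$. Remove four copies of $c$, and distribute the remaining copies of each element of $S$ as evenly as possible between two sequences $D_1$ and $D_2$. Up to order,
\[
D=(D_1,D_2,c,c,c,c).
\]
The ratios $e(D_i)^2/e(D)$ are bounded below by a positive constant depending only on $S$. So we may assume that $e(D_1)$ and $e(D_2)$ exceed any given constant depending on $S$ and $m$.

In $\Lambda(c,c)$, the sublattices spanned by $\{a_1,Nb_1+a_2\}$ and by $\{a_2,Nb_2+a_1\}$ are orthogonal complements of each other. Each is isomorphic to $\Lambda(cN)$ and has quotient $\Lambda(c/N)$. We therefore obtain abelian varieties $X$ of type $D$ with complementary subvarieties $Y$ and $Z$, whose types are as follows:
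\[
\begin{array}{ll}
Y:\ (D_1,cN), & X/Z:\ (D_1,c/N),\\[1mm]
Z:\ (D_2,c,c,cN),\qquad & X/Y:\ (D_2,c/N,c,c).
\end{array}
\]
The complex structures on $Y$ and $Z$ can be chosen independently, and we take both to be general. Then $X/Z$ and $X/Y$, which are their quotients by fixed finite subgroups, are general of their types as well. We check the assumptions of Proposition \ref{prop_glue}.

\vspace{1mm}
\noindent
(a), (c) In the types of $Y$ and $Z$, keep $cN$ as the last entry and arrange the other entries in nondecreasing order. By \eqref{eq_recursion} and Claim \ref{claim_bound}, both sequences have
\[
\sigma_\theta\leq\frac{\theta}{cN}(1+A)\leq\frac{1+A}{N}.
\]
By Theorem \ref{thm_criterion}, $Y$ and $Z$ satisfy $(V_{m,h})$. This gives (c). Since $h\leq1$, it also gives (a) by Lemma \ref{lem_rules} (3).

\vspace{1mm}
\noindent
(b) All elements of $N^{-1}S$ are less than $1$, so $S\cup N^{-1}S$ satisfies the hypotheses of the proposition. Since $e(D_1,c/N)$ is large, $X/Z$ satisfies $(V_{m-1,1})$ by induction.

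\vspace{1mm}
\noindent
(d) We may assume $e(D_2,c/N)\geq1$. Arrange this sequence in nondecreasing order and apply Lemma \ref{lem_flags} (3) to it with $t=3$. By \eqref{eq_three}, the last of the resulting integers $M_i$ is at most $4$. Append the integers $2$ and $1$, corresponding to the last two entries $c,c$. Lemma \ref{lem_flags} (2) then gives a flag in $\Lambda(D_2,c/N,c,c)$. Its last two slopes are at least $c/2\geq\mu$, and the others exceed $3\geq\mu$. So $\beta\leq1/\mu$ for one abelian variety of this type, and hence for a general one.

\vspace{1mm}
By Proposition \ref{prop_glue}, $X$ satisfies $(V_{m,1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_all}]
Let $B=B(p,4)$ be as in Corollary \ref{cor_large}. Choose $C_p\geq1$ such that $C_p\geq C(S,p+1)$ for each of the finitely many sets $S$ of positive integers less than $B$ which do not contain both $4$ and $5$.

Let $D=(d_1,\dots,d_g)$ be a polarization type with $d_1\cdots d_g\geq C_p4^g$. If $d_g\geq B$, then $D$ satisfies $(V_{p+1,1})$ by Corollary \ref{cor_large}. Suppose that $d_g<B$. Since $d_1|d_2|\cdots|d_g$, the numbers $4$ and $5$ do not both occur in $D$. So $D$ satisfies $(V_{p+1,1})$ by Proposition \ref{prop_bounded}. In either case, Lemma \ref{lem_koszul} shows that a general polarized abelian variety of type $D$ satisfies $(N_p)$.
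\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_five}]
If $(X,A)$ is general of type $(d_1,\dots,d_g)$, then $(X,A^5)$ is general of type $(5d_1,\dots,5d_g)$. We have $\chi(A^5)\geq5^g\geq C_p4^g$ as soon as $g\geq\log C_p/\log(5/4)$.
\end{proof}

\begin{thebibliography}{LPP}

\bibitem[At]{At} M.~F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. (3) \textbf{7} (1957).

\bibitem[Ca]{Ca} F.~Caucci, \emph{The basepoint-freeness threshold and syzygies of abelian varieties}, Algebra Number Theory \textbf{14} (2020).

\bibitem[FG]{FG} L.~Fuentes Garc\'{\i}a, \emph{A note on the global generation of primitive line bundles on abelian varieties}, Geom. Dedicata \textbf{117} (2006).

\bibitem[Gr]{Gr} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties, II}, J. Differential Geom. \textbf{20} (1984).

\bibitem[HT]{HT} J.-M. Hwang and W.-K. To, \emph{Buser--Sarnak invariant and projective normality of abelian varieties}, in: Complex and differential geometry, Springer Proc. Math. \textbf{8}, 2011.

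\bibitem[I1]{I1} A.~Ito, \emph{Higher syzygies on general polarized abelian varieties of type $(1,\dots,1,d)$}, arXiv:2011.09687.

\bibitem[I2]{I2} A.~Ito, \emph{Projective normality and basepoint-freeness thresholds of general polarized abelian varieties}, arXiv:2204.10035.

\bibitem[I3]{I3} A.~Ito, \emph{Remarks on basepoint-freeness thresholds of polarized abelian surfaces}, arXiv:2605.19353.

\bibitem[Ji]{Ji} Z.~Jiang, \emph{Cohomological rank functions and syzygies of abelian varieties}, Math. Z. \textbf{300} (2022).

\bibitem[JP]{JP} Z.~Jiang and G.~Pareschi, \emph{Cohomological rank functions on abelian varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020).

\bibitem[LPP]{LPP} R.~Lazarsfeld, G.~Pareschi and M.~Popa, \emph{Local positivity, multiplier ideals, and syzygies of abelian varieties}, Algebra Number Theory \textbf{5} (2011).

\bibitem[MB]{MB} L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbb P^1$, II}, Ast\'erisque \textbf{86} (1981).

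\bibitem[Mu]{Mu} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[NO]{NO} P.~Norman and F.~Oort, \emph{Moduli of abelian varieties}, Ann. of Math. (2) \textbf{112} (1980).

\bibitem[Od]{Od} T.~Oda, \emph{Vector bundles on an elliptic curve}, Nagoya Math. J. \textbf{43} (1971).

\bibitem[Pa]{Pa} G.~Pareschi, \emph{Syzygies of abelian varieties}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem[PP]{PP} G.~Pareschi and M.~Popa, \emph{Regularity on abelian varieties III: relationship with generic vanishing and applications}, in: Grassmannians, moduli spaces and vector bundles, Clay Math. Proc. \textbf{14}, 2011.

\bibitem[Ro]{Ro} A.~Rojas, \emph{The basepoint-freeness threshold of a very general abelian surface}, Selecta Math. (N.S.) \textbf{28} (2022).

\bibitem[Ru]{Ru} E.~Rubei, \emph{Projective normality of abelian varieties with a line bundle of type $(2,\dots)$}, Boll. Unione Mat. Ital. Sez. B (8) \textbf{1} (1998).

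\end{thebibliography}

\end{document}
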